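\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\setlist[enumerate]{nosep}

\theoremstyle{plain}
\newtheorem{main}{Main Theorem}
\newtheorem*{ucorollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}
\newcommand{\mc}{\mathcal}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\TL}{\mathrm{TL}}
\newcommand{\tc}{\mathsf x}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathfrak B}

\begin{document}
\title[Quantum Groups above the Hyperoctahedral Group]{Unitary Quantum Groups above the Hyperoctahedral Group:\\ Semigroups without Easiness}
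\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study all compact quantum groups between the hyperoctahedral group $H_N$ and the free unitary quantum group $U_N^+$, for $N$ large and with no assumption of easiness. Unless such a quantum group preserves the diagonal matrices, there are only five possibilities for its projective version. If it contains the scalars and acts irreducibly on the traceless matrices, it is a cocycle twist of a unique easy quantum group from an explicit list. The list consists of the quantum groups which Mang and Weber attached to additive semigroups, and of three periodic series. For odd $N$ we also classify the remaining, orthogonal type. Non-trivial twists occur in continuous families.
\end{abstract}
\maketitle

\section*{Introduction}

A quantum group is easy if its intertwiners are spanned by partitions \cite{BaSp09}. Mang and Weber found all easy quantum groups between $U_N$ and $U_N^+$ \cite{MaWe1,MaWe2}. Most of them are indexed by subsemigroups of $(\mathbb N_0,+)$. They asked what else lies in this interval. The same question is raised for the much larger interval from the finite group $H_N$ to $U_N^+$ in \cite{Ba19}.

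The difficulty is that a relation may now be any linear combination of partitions, on any number of points. We overcome it for large $N$. A character estimate bounds the length of the first alternating relation independently of $N$. At bounded length, linear combinations separate into single partitions as $N\to\infty$, and we turn this approximate information into exact relations. The non-alternating relations, whose length cannot be bounded, are then determined from the fusion rules. The semigroups reappear there as translation invariant partial orders on $\Z$. Earlier work is discussed in Section~\ref{sec:remarks}.

\section{Main Results}
\label{sec:main}

Let $H_N$ be the group of signed permutation matrices and $\T$ the group of scalar unitaries. Let $G\subseteq U_N^+$ have fundamental representation $u$. The \emph{planar algebra} of $G$ consists of the fixed vectors of the alternating tensor products of $u$ and $\bar u$. It determines the projective version of $G$. We call $G$ \emph{monomial} if the diagonal matrices form a subrepresentation of $u\otimes\bar u$. The $u_{ij}$ are then partial isometries. By $\bar U_N$ and $\bar O_N$ we denote the $q=-1$ twists of $U_N$ and $O_N$; see Section~\ref{sub:twist}.

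\begin{main}
\label{main1}
There is $N_0$ such that the following holds for all $N\geq N_0$. If $H_N\subseteq G\subseteq U_N^+$ and $G$ is not monomial, then $G$ has the same planar algebra as one of
\[U_N^+,\qquad U_N,\qquad \bar U_N,\qquad O_N,\qquad \bar O_N.\]
\end{main}

To describe $G$ itself, consider two-colored pairings on one line with equally many white and black points. Read the colors as a walk on $\Z$: a white point is a step from $h$ to $h+1$ and a black point a step from $h+1$ to $h$. In both cases $h$ is the \emph{height} of the point. For a possibly empty subsemigroup $D$ of $(\mathbb N_0,+)$ and for $w\geq1$ we have the following categories of such pairings.
\begin{itemize}[leftmargin=3em]
\item[$\mc I_D$:] Blocks join points of opposite color and equal height. Blocks whose heights differ by an element of $D$ do not cross.
\item[$\mc S_w$:] Blocks join points of opposite color whose heights agree modulo $w$.
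\item[$\mc S_w^*$:] Blocks join points whose heights differ by a multiple $kw$ of $w$. Their colors are opposite for even $k$ and equal for odd $k$.
\item[$\mc S_w^+$:] Blocks join points whose heights agree modulo $w$. Blocks in the same residue class do not cross.
\end{itemize}
The first two families are those of \cite{MaWe1,MaWe2}. We call $G$ a \emph{twist} of $G'$ if some unitary monoidal equivalence $\Rep G\to\Rep G'$ matches the fundamental representations. Here such an equivalence preserves dimensions, so it comes from a unitary $2$-cocycle \cite{BiDRVa06}.

\begin{main}
\label{main2}
Let $N\geq N_0$, let $\T H_N\subseteq G\subseteq U_N^+$, and suppose that $G$ is not monomial.
\begin{enumerate}[label=(\alph*)]
\item If $u\otimes\bar u$ has two irreducible summands, then $G$ is a twist of exactly one of the easy quantum groups with categories $\mc I_D$, $\mc S_w$, $\mc S_w^*$, $\mc S_w^+$.
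\item Otherwise $u\otimes\bar u$ has three irreducible summands. If $N$ is odd, there are then $w\geq0$ and a translation invariant graph on $\Z/w\Z$ with the following property. Form the graph product of copies of $\mc O(SO_N)$, with fundamental representations $v^{(i)}$, and its crossed product by $\Z=\langle z\rangle$ acting by translation. Then $G$ is a twist of the resulting quantum group, with fundamental representation $v^{(0)}z$.
\end{enumerate}
\end{main}

If $G$ does not contain $\T$, the theorem applies to $\T G$. It then describes the fixed vectors of all words with as many factors $u$ as $\bar u$. Twists cannot be omitted from the statement; see Section~\ref{sub:examples}.

An orthogonal quantum group containing $-1$ is determined by its planar algebra, and that of $O_N^*$ is that of $U_N$. So Main Theorem~\ref{main1} has the following special case.

\begin{ucorollary}
If $N\geq N_0$ and $H_N\subseteq G\subseteq O_N^+$, then $G\subseteq H_N^+$, or $G$ is one of $O_N$, $\bar O_N$, $O_N^*$, $\bar O_N^*$, $O_N^+$.
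\end{ucorollary}

The constant $N_0$ comes from a compactness argument and we do not compute it. We do not classify the monomial quantum groups. In case (b) with $N$ even we determine only the planar algebra.

\section{Reminder on Invariant Tensors}

\subsection{Partitions}
Put $V=\C^N$ and identify $\bar V$ with $V$ through the standard basis. We write $(a_1,\dots,a_m)$ for $e_{a_1}\otimes\dots\otimes e_{a_m}$. For a partition $\pi$ of $m$ legs, $T_\pi$ is the sum of all tuples which are constant on the blocks of $\pi$. The $T_\pi$ with blocks of even size span the $H_N$-invariants, and they form a basis if $N\geq m$. \emph{Coefficients} refer to this basis. The partition with a single block of size four is denoted by $\delta$.

The legs of a tensor are ordered cyclically. Cutting them into two intervals turns the tensor into an operator, whose Hilbert--Schmidt norm is the norm $\|\cdot\|$ of the tensor. In particular, permutations are pairings. The \emph{crossing} is $(12)\in S_2$ and the \emph{triple crossing} is $\tc=(13)\in S_3$.

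An $H_N$-invariant operator on $V^{\otimes n}$ acts on tuples with distinct entries through an element of $\C[S_n]$, its \emph{symbol}. The symbol is the part of the expansion supported on permutations. Taking symbols is a $*$-homomorphism.

\subsection{Planar Algebras}
In this article a \emph{planar algebra} $P$ is a family of spaces $P(m)$ of $H_N$-invariant tensors, one for each even $m$ and each of the two alternating colorings of the legs. It must contain $\sum_a(a,a)$ and be closed under rotation, tensor products, contraction of neighboring legs, and adjoints. Rotation by one leg exchanges the colorings. We usually suppress the coloring.

Read as operators on $V^{\otimes n}$, the elements of $P(2n)$ form a $C^*$-algebra $P_n$. Ranges of its projections are called \emph{$P$-spaces}. They decompose into irreducibles and obey Frobenius reciprocity. A quantum group is monomial if and only if its planar algebra contains $T_\delta$.

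The smallest planar algebra is $\TL$, spanned by the non-crossing pairings. It belongs to $U_N^+$ \cite{Ba97}. Its irreducible spaces are the joint kernels $V_j\subseteq V^{\otimes j}$ of the contractions of legs $i,i+1$. They satisfy $V_j\otimes V\cong V_{j-1}\oplus V_{j+1}$. Let $p_j$ be the projection onto $V_j$.

\subsection{The Sign Twist}
\label{sub:twist}
Let $\Theta$ multiply a tuple by $-1$ raised to its number of inversions. Consider tuples in which each value occurs an even number of times. For these, the sign is multiplicative under concatenation. It is unchanged by rotation, reversal, renaming of values, and deletion of two equal neighbors. Hence $\Theta$ maps each planar algebra isomorphically onto a planar algebra. Those of $\bar U_N$ and $\bar O_N$ are the images of those of $U_N$ and $O_N$.

\section{The Length of the First Relation}

\begin{proposition}
\label{prop:bound}
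If $N\geq100$ and $P\neq\TL$, then $P(m)\neq\TL(m)$ for some $m\leq18$.
\end{proposition}

\begin{proof}
Let $2k$ be the least such $m$, and assume $k\geq10$. By minimality, $V_j$ is an irreducible $P$-space for $j<k$. Choose $f\neq0$ in $P(2k)$ orthogonal to $\TL(2k)$. A contraction of two neighboring legs of $f$ lies in $\TL$ and is orthogonal to $\TL$, so it vanishes. After scaling, $f$ is therefore an isometry $V_{k-1}\to V_{k+1}$. With $d_j=\dim V_j$, put
\[h=ff^*-\frac{d_{k-1}}{d_{k+1}}\,p_{k+1}.\]
This operator is traceless and supported on $V_{k+1}$, hence orthogonal to $\TL$. Moreover $\|h\|^2\leq d_{k-1}$.

Let $r=\operatorname{diag}(-1,1,\dots,1)$ and let $\chi_j$ be its trace on $V_j$. From $d_{j+1}=Nd_j-d_{j-1}$ and $\chi_{j+1}=(N-2)\chi_j-\chi_{j-1}$ we get
\[N-1\leq d_{j+1}/d_j\leq N,\qquad N-3\leq\chi_{j+1}/\chi_j\leq N-2.\]
Since $f$ intertwines the action of $r$,
\begin{equation}
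\label{eq:lower}
\tr\big(h\,r^{\otimes(k+1)}\big)=\chi_{k-1}\Big(1-\frac{d_{k-1}\chi_{k+1}}{d_{k+1}\chi_{k-1}}\Big)\geq\frac{(N-3)^{k-1}}{N}.
\end{equation}

Now write $k+1=b+b'$ with $b=\lfloor(k+1)/2\rfloor$. Cut $h$ vertically, to obtain an operator $h'$ from its $2b$ left legs to its $2b'$ right legs. The trace in \eqref{eq:lower} is the matrix coefficient of $h'$ at the vectors $r^{\otimes b}$ and $r^{\otimes b'}$. So it is at most $\|h'\|_{\mathrm{op}}N^{(k+1)/2}$.

Let $q\in\TL$ project onto a copy of $V_j$ in $V^{\otimes2b}$. If $j+2b'<2k$, then $h'q\in\TL$ by minimality, and so $h'q=0$. Thus $h'$ is supported on copies of $V_j$ with $k-2\leq j\leq k+1$. If $W$ is a non-zero $P$-subspace of such a $V_j$, then $W\otimes V^{\otimes(j-k+2)}$ contains the irreducible space $V_{k-2}$. Hence $\dim W\geq d_{k-2}/N^3$. This is a lower bound for the multiplicity of each non-zero singular value of $h'$. Therefore
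\[\|h'\|_{\mathrm{op}}^2\leq N^3d_{k-1}/d_{k-2}\leq N^4.\]
Comparing with \eqref{eq:lower} gives $\big((N-3)/\sqrt N\big)^{k-1}\leq N^4$. This is false for $k\geq10$ and $N\geq100$.
\end{proof}

\section{Asymptotic Partitions}
\label{sec:limit}

In this section and the next we fix a sequence of planar algebras $P$ with $N\to\infty$. Each statement concerns a bounded number of legs and is meant for all large $N$ in the sequence. We write $f\approx g$ for $\|f-g\|=o(\|g\|)$.

The Gram matrix of the vectors $\hat T_\pi=T_\pi/\|T_\pi\|$ tends to the identity. In the coordinates given by this basis, we may pass to a subsequence along which every subspace $P(m)$ converges. Put
\[\mc A=\{\pi\mid f\approx T_\pi\text{ for some }f\in P\}.\]
This set of alternately colored partitions is closed under rotation, adjoints and tensor products.

An irreducible $S_N$-submodule of $V^{\otimes n}$ has \emph{depth} $j$ if its Young diagram has $j$ boxes outside the first row. Then $j\leq n$, its dimension is of order $N^j$, and its multiplicity is bounded independently of $N$. The depth of an irreducible $P$-space is the largest depth $j$ of its $S_N$-constituents, so its dimension is also of order $N^j$. Let $E_j\in P_n$ be the central projection onto the sum of the irreducible $P$-spaces of depth $j$.

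For an interval $I$ of legs, let $t_I(\pi)$ be the number of \emph{through blocks} of $\pi$, that is, of blocks meeting both $I$ and its complement.

\begin{lemma}
\label{lem:span}
The limit of $P(m)$ is spanned by the partitions in $\mc A$. If $E_j$ acts on the legs in $I$, the limit of $E_jP(m)$ is spanned by those with $t_I(\pi)=j$.
\end{lemma}

\begin{proof}
On the legs in $I$, let $F_j$ be the projection onto the $S_N$-constituents of depth $j$. As an operator into these legs, $T_\pi$ is a multiple of a partial isometry with range isomorphic to $V^{\otimes t}$, where $t=t_I(\pi)$. All but $O(N^{t-1})$ dimensions of this range have depth $t$. So $F_j$ converges to the coordinate projection onto $\{\pi\mid t_I(\pi)=j\}$.

Let $f\in P(m)$ be a unit vector, read as an operator into the legs in $I$. The eigenspaces of $ff^*$ are sums of irreducible $P$-spaces. In such a space of depth $j$, the $S_N$-constituents of other depths make up a fraction $O(1/N)$ of the dimension. Hence $\|E_jf-F_jf\|\to0$. As $E_jf\in P(m)$, the limit of $P(m)$ is invariant under all these coordinate projections.

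It remains to see that the numbers $t_I(\pi)$ determine $\pi$. For legs $i<j$, the number $t_{[i,j[}+t_{]i,j]}-t_{[i,j]}-t_{]i,j[}$ is non-zero exactly if $i$ and $j$ are cyclically consecutive elements of one block. This recovers the blocks.
\end{proof}

\begin{lemma}
\label{lem:glue}
Glue $\pi,\rho\in\mc A$ along an interval of legs. If they induce the same partition on this interval, with the same through blocks, then the composite $\rho\pi$ lies in $\mc A$.
\end{lemma}

\begin{proof}
Let $t$ be the number of through blocks. Then $\hat T_\rho\hat T_\pi=N^{-t/2}\hat T_{\rho\pi}$ and $\|\hat T_\rho\|_{\mathrm{op}}=N^{-t/2}$. Choose $f\approx\hat T_\pi$ and $g\approx\hat T_\rho$ in $P$. By Lemma~\ref{lem:span} we may assume $f=E_tf$. The non-zero singular values of $f$ then have multiplicity of order $N^t$, so $\|f\|_{\mathrm{op}}=O(N^{-t/2})$. Thus
\[\|gf-\hat T_\rho\hat T_\pi\|\leq\|g-\hat T_\rho\|\,\|f\|_{\mathrm{op}}+\|\hat T_\rho\|_{\mathrm{op}}\|f-\hat T_\pi\|=o(N^{-t/2}).\qedhere\]
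\end{proof}

In particular, within $\mc A$ we may compose permutations, delete a block formed by two neighbors, and glue a partition to its own adjoint along any interval. Arbitrary compositions are not available.

\begin{lemma}
\label{lem:pairs}
If $T_\delta\notin P$, then $\mc A$ consists of pairings.
\end{lemma}

\begin{proof}
Let $i<j<k$ lie in one block of $\pi\in\mc A$. Glue $\pi$ to its adjoint along $]j,k]$. Now $j$ and its mirror image are neighbors in a block which also contains $i$. Glue the result to its adjoint along all legs but these two. This gives $\delta\in\mc A$, so $E_1\neq0$ on $V\otimes V$.

Under $H_N$, the space $V\otimes V=M_N(\C)$ splits into four inequivalent irreducibles: scalar, traceless diagonal, symmetric off-diagonal, and antisymmetric matrices. The last two have dimension $N(N-1)/2$. Hence $E_0+E_1=T_\delta$.
\end{proof}

Suppose that $\mc A$ consists of pairings, and let $\Gamma_n$ be the group $\mc A\cap S_n$. We record two consequences of Lemma~\ref{lem:span}. First, $E_j=0$ on $V^{\otimes n}$ unless $j\equiv n\pmod 2$. Second, the symbol is injective on $E_nP_n$, which has dimension $|\Gamma_n|$. It vanishes on $(1-E_n)P_n$, since an operator with non-zero symbol has rank of order $N^n$.

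\section{\texorpdfstring{The Triple Crossing\\{[Main Theorem~\ref*{main1}]}}{The Triple Crossing}}

Throughout this section $\mc A$ consists of pairings. We first show that an approximate triple crossing forces an exact one, and then that an approximate one exists.

\subsection{From Approximate to Exact Relations}

\begin{proposition}
\label{prop:exact}
Let $\tc\in\mc A$. After replacing $P$ by $\Theta P$ if necessary, $T_\tc\in P$, and one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $P(4)$ is spanned by the three pairings.
\item $P(4)=\TL(4)$ and $P(6)=\TL(6)\oplus\C T_\tc$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\mc A$ contains the crossing. Then $\dim P_2=3$ and $T_\delta\notin P$. By the decomposition of $M_N(\C)$ above, $P_2$ contains the projection onto the antisymmetric matrices or the one onto the symmetric off-diagonal matrices. So it contains $T_{(12)}$ or $T_{(12)}-2T_\delta=-\Theta T_{(12)}$. This gives (i).

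Now suppose that $\mc A$ does not contain the crossing. As $\tc\in\mc A$, the group $\Gamma_n$ contains all permutations which preserve the parity of positions. It contains no others. Indeed, conjugating a suitable transposition by any other permutation would give a transposition of an odd and an even position in $\Gamma_{n+2}$. Then $\Gamma_{n+2}=S_{n+2}$, and deleting vertical lines would give the crossing.

Every crossing pairing of six legs other than $\tc$ is a rotation of $(12)\in S_3$ or of a $3$-cycle. So $\tc$ is the only crossing pairing of six legs in $\mc A$. For each coloring there is therefore a unique $S\in P(6)$ with coefficient $1$ at $\tc$ and $0$ at the non-crossing pairings, and $S\approx T_\tc$. By uniqueness, rotation by one leg exchanges these two elements. Put $S_1=S\otimes1$ and $S_2=1\otimes S$ in $P_4$, with symbols $s_1$ and $s_2$.

\textbf{Step 1: The symbols commute.} The symbols of $P_4$ form a $C^*$-algebra of dimension $|\Gamma_4|=4$. Its elements $1,s_1,s_2,s_1s_2$ are asymptotically orthonormal for the trace of $\C[S_4]$, and they asymptotically commute. So the algebra is not $M_2(\C)$, and hence it is commutative.

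\textbf{Step 2: The pairings in $S$.} The three pairings with two crossings form one orbit under rotation by two legs. So they have a common coefficient $\beta$. Let $\varepsilon$ be the largest modulus of a coefficient of $S$ at a pairing other than $\tc$. Then $\varepsilon\to0$.

No term of $s_2s_1$ moves the last entry of $(a,b,c,d)$ to the front. In $s_1s_2$, the coefficient of $(d,c,a,b)$ is $2\beta+O(\varepsilon^2)$. The coefficient of $(d,a,c,b)$ is that of $(12)$ in $S$, up to $O(\varepsilon^2)$. Both must vanish. Using both colorings, we conclude $\varepsilon=O(\varepsilon^2)$, so $\varepsilon=0$.

\textbf{Step 3: The other partitions in $S$.} Number the inputs of $S$ by $1,2,3$ and its outputs by $6,5,4$, from left to right. Let $x_{ij}$ be the coefficient of the partition into $\{i,j\}$ and a block of size four. By rotation, $x_{14}=x_{25}=x_{36}$ is the same number $\kappa$ for both colorings. For $a\neq b$,
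\[S(a,a,b)=(1+\kappa)(b,a,a)+x_{35}(a,b,a)+x_{34}(a,a,b)+x_{12}(b,b,b).\]

The operator $S_1S_2-S_2S_1$ has symbol zero, and $E_3=0$. So its support is an $H_N$-module of dimension $O(N^2)$. For distinct $a,a',b,c$ consider
\[\eta=(a,a,b,c)-(a',a',b,c).\]
This vector is odd under the sign changes at $b$ and at $c$, is even under those at other indices, and generates the standard module of $S_{N-2}$. Its $H_N$-constituents thus have dimension of order $N^3$. Hence $S_1S_2\eta=S_2S_1\eta$.

The left side is $(b,c,a,a)-(b,c,a',a')$. On the right side, the terms beginning with $a$ are $x_{35}(a,c,a,b)+x_{34}(a,c,b,a)$. So $x_{35}=x_{34}=0$ for both colorings, and $x_{ij}=0$ unless $j=i+3$. The coefficient of $(b,c,a,a)$ now gives $(1+\kappa)^2=1$.

Finally, let $y$ be the coefficient of the block of size six. Contracting legs $1$ and $2$ of $S$ gives an element of $P(4)=\TL(4)$ with coefficient $2\kappa+y$ at $\delta$. So $y=-2\kappa$. For $\kappa=0$ we obtain $S=T_\tc$, and for $\kappa=-2$ we obtain $S=-\Theta T_\tc$.
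\end{proof}

\subsection{Existence of the Approximate Relation}
Assume now that $P\neq\TL$. By Proposition~\ref{prop:bound} and Lemma~\ref{lem:span}, $\mc A$ contains a crossing pairing.

An \emph{arch of width} $j\geq1$ is an interval whose end points form a block and whose $j$ inner legs are paired with legs outside it. Delete blocks of neighbors from a crossing pairing for as long as possible. A shortest remaining block then bounds an arch.

Glue a pairing with an arch of width $j$ to its adjoint, along the complement of the arch. The result $\pi_j$ consists of $j$ vertical lines, crossed by one upper and one lower block. It has an arch of width two on its left and another on its right. For odd $j$ these begin with different colors. In any case $\pi_2\in\mc A$ for at least one coloring. Rotated by one leg, $\pi_2$ is the permutation $(13)(24)$.

\begin{lemma}
\label{lem:both}
The pairing $\pi_2$ lies in $\mc A$ for both colorings.
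\end{lemma}

\begin{proof}
Suppose not. Then no element of $\mc A$ has an arch of width one, and all arches of width two begin with the same color. This excludes every crossing pairing of at most six legs, so $P(6)=\TL(6)$.

Consider five consecutive legs of an element of $\mc A$ which carry two blocks and one through line. If there is a crossing among these three, then either the blocks are $\{1,4\}$ and $\{2,5\}$, or there is an arch of width one, possibly after deleting a block of neighbors. Both are excluded. Hence $\dim E_1P_5=25$, as for $\TL$. So $V$ is the only irreducible $P$-space of depth one in $V^{\otimes5}$.

For the coloring with $\pi_2\in\mc A$, take a self-adjoint $f\in P_4$ with $f\approx T_{\pi_2}/N$. The operator $T_{\pi_2}/N$ is a projection whose range is isomorphic to $V\otimes V$ as an $H_N$-module. The ideal $(1-p_4)P_4$ lies in $\TL$, since $P(6)=\TL(6)$. It is thus asymptotically orthogonal to $f$, and $p_4f\approx f$. The spectral projection of $p_4f$ for $[\frac12,\infty[$ is then also $\approx T_{\pi_2}/N$. Its range is a $P$-space $W\subseteq V_4$ of dimension $N^2+o(N^2)$. It contains copies of both $H_N$-constituents of $V\otimes V$ of dimension $N(N-1)/2$.

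By Frobenius reciprocity, $W\otimes V$ contains the irreducible $P$-space $V_3$, of dimension $N^3-2N$. The complement has dimension $o(N^3)$. As depths in $V^{\otimes 5}$ are odd, it consists of copies of $V$. But a copy of $V$ would give a non-zero morphism $V\otimes V\to V_4$, and $\TL$ has none. So $\dim W=N^2-2$.

Removing the two large constituents leaves an $S_N$-submodule of $V^{\otimes4}$ of dimension $N-2$. Constituents of positive depth have dimension at least $N-1$, so $S_N$ acts trivially on it. But the $S_N$-invariants of $V^{\otimes4}$ have dimension $15$, a contradiction.
\end{proof}

\begin{proposition}
\label{prop:x}
If $P\neq\TL$, then $\tc\in\mc A$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:both}, $\Gamma_n$ contains all the permutations $(i,i+2)(i+1,i+3)$. They generate the even permutations which preserve the parity of positions. In particular, $\mc A$ contains $(13)(46)$ and $(13)(57)$. The first is a rotation of $\tc\otimes\tc$. The second consists of two copies of $\tc$ separated by a line.

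So $P_6$ contains a self-adjoint element $\approx\hat T_\tc\hat T_\tc^*$. One of its spectral projections has rank one, and its range is spanned by a unit vector $\xi\approx\hat T_\tc$. There is such a vector for each coloring. The line $\C\xi$ is $H_N$-stable and $\xi$ is close to an invariant vector, so $\xi$ is $H_N$-invariant.

Apply these rank one projections to the approximants of the two permutations. The first gives $\xi\otimes\xi\in P$. The second gives a non-zero operator in $P$ of the form $x\otimes\xi\mapsto\xi\otimes cx$ for $x\in V$. As $c$ commutes with $H_N$, it is scalar. Thus, within $P$, copies of $\xi$ can be created and removed in pairs and moved across legs.

Put $P^1(m)=\{T\mid\xi\otimes T\in P\}$. By the last paragraph, $P^1$ is closed under rotation, contraction and adjoints, and $P\otimes P^1\subseteq P^1$ and $P^1\otimes P^1\subseteq P$. So $\tilde P=P+P^1$ is a planar algebra. The limit of $P^1$ is spanned by the pairings $\rho$ with $\tc\otimes\rho\in\mc A$.

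Suppose $\tc\notin\mc A$. Then $P^1(0)=0$, so $P$ and $P^1$ are orthogonal. Consequently the asymptotic partitions of $\tilde P$ are pairings, and they include $\tc$. So Proposition~\ref{prop:exact} applies to $\tilde P$. Moreover, the map $\gamma$ which is $1$ on $P$ and $-1$ on $P^1$ is a trace preserving $*$-automorphism of each $\tilde P_n$.

In case (i), the minimal projections of $\tilde P_2\cong\C^3$ have the distinct ranks $1$, $N(N-1)/2$ and $N(N+1)/2-1$. So $\gamma$ fixes them and $P_2=\tilde P_2$. Then $\mc A$ contains the crossing, and hence $\tc$.

In case (ii), the minimal projections of $p_3\tilde P_3\cong\C^2$ have the distinct ranks $N^2(N\pm1)/2-N$. So $\gamma$ fixes them, $P_3=\tilde P_3$, and again $\tc\in\mc A$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main1}]
Otherwise there is a sequence of counterexamples with $N\to\infty$. Their planar algebras $P$ differ from $\TL$ and do not contain $T_\delta$. By Lemma~\ref{lem:pairs} and Proposition~\ref{prop:x}, the conclusion of Proposition~\ref{prop:exact} holds for large $N$. Apply $\Theta$ if necessary, so that $T_\tc\in P$.

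Then $P$ is invariant under all permutations of legs of equal color. Permuting legs, we extend $P$ to all words with equally many white and black legs, and we extend it by zero to the other words. This gives a category containing all flips. By Tannaka--Krein duality \cite{Wo88}, $P$ is the planar algebra of a closed group $H$ with $\T H_N\subseteq H\subseteq U_N$; compare \cite{BiDu13}.

In case (i), $g\otimes\bar g=\bar g\otimes g$ for $g\in H$, so $H$ lies in $\hat H=\T O_N$. In case (ii), put $\hat H=U_N$. In both cases $H$ and $\hat H$ have the same invariant subspaces in $M_N(\C)$. If $H/\T$ is infinite, the Lie algebra of $H$ is therefore that of $\hat H$. As $H\supseteq H_N$, we get $H=\hat H$, so $P$ was no counterexample.

If $H/\T$ is finite, the reflections of order two in $H$ generate a finite normal subgroup containing $H_N$. It is an irreducible reflection group of rank $N\geq9$ and of order greater than $(N+1)!$. By \cite{ShTo54} it is an imprimitive group $G(m,p,N)$. Its diagonal subgroup is its largest abelian normal subgroup, and so spans an $H$-invariant subspace of $M_N(\C)$ of dimension $N$. But $\hat H$ has no such subspace.
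\end{proof}

\section{Realizations of Partial Orders}
\label{sec:real}

From now on $N\geq N_0$ is fixed. In this section $\T\subseteq G$, and the planar algebra of $G$ is isomorphic to that of $L$, where $L$ is $O_N^+$ or $U_N$. By Main Theorem~\ref{main1} this covers Main Theorem~\ref{main2}~(a).

\subsection{The Local Category}
Let $\mc L$ be the rigid $C^*$-$2$-category with objects $0,1$ generated by the fundamental representation $v\colon0\to1$ of $L$. We compose $1$-morphisms from left to right. Both $\End(0)$ and $\End(1)$ are copies of $\K=\Rep PL$. Write $v\bar v=1\oplus U$. We use the following facts.
\begin{enumerate}[label=(K\arabic*)]
\item $\K$ has infinitely many irreducibles, and each non-trivial one generates $\K$ under products, sums and subobjects. Each irreducible of $\mc L$ other than the units has dimension greater than one.
\item $U\subseteq UU$, and $U$ is the only irreducible of $\K$ of its dimension.
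\item Up to isomorphism, the unitary tensor autoequivalences of $\K$ are the identity and, for $L=U_N$, complex conjugation. The latter moves some irreducibles.
\end{enumerate}
The first two are standard. For $L=U_N$, (K3) is a case of the theorem of \cite{NeTu11} that the autoequivalence group of $\Rep K$ is $H^2(\widehat{Z(K)},\T)\rtimes\operatorname{Out}(K)$ for compact connected $K$. For $L=O_N^+$ it holds because $\K$ is generated by the duality of $U$ and the one-dimensional space $\Hom(U,UU)$.

Since $\T\subseteq G$, the category $\Rep G$ is $\Z$-graded, with $u$ in degree one. We view it as a $2$-category with objects $a\in\Z$, in which $\Hom(a,b)$ is the part of degree $b-a$. For each height $i$, the $1$-morphism $u\colon i\to i+1$ generates a full copy of $\mc L$.

Let $\B$ be the Q-system completion of this $2$-category: its objects are Q-systems and its $1$-morphisms are bimodules. Translation of $\Z$ acts on $\B$. We use the universal property of the completion \cite{CHJP22,ChPe22}. It says that unitary $2$-functors into $\B$, their transformations and their modifications extend to the completion of the source, uniquely up to unitary isomorphism. Note that $\mc L$ lies in the completion of either of its corners $\End(0)$, $\End(1)$.

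\subsection{Words and Relations}
Let $\prec$ be a partial order on a finite interval of heights such that $i\prec j$ implies $i<j$. An \emph{ideal} is a downward closed subset. A height $i$ is \emph{free} at an ideal $I$ if both $I\setminus\{i\}$ and $I\cup\{i\}$ are ideals. These two then form an \emph{edge} of height $i$. Two or three pairwise incomparable free heights span a \emph{square} or a \emph{cube}.

\begin{definition}
A \emph{realization} of $\prec$ consists of the following data.
\begin{enumerate}[label=(\arabic*)]
\item For each ideal, a simple object of $\B$.
\item For each edge, of height $i$, a unitary $2$-functor $X\mapsto X_i$ from $\mc L$ to $\B$ sending $0,1$ to the objects at its ends.
\item For each square, of heights $i,j$, unitary \emph{crossings} $X_iY_j\to Y_jX_i$ which are natural and multiplicative in both $X$ and $Y$.
\end{enumerate}
The crossings must satisfy the Yang--Baxter equation on each cube. Along the initial segments of the interval, the objects and functors must be the given ones.
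\end{definition}

If $i$ is free at $I$, we write $\K_i$ for the resulting image of $\K$ in $\End(I)$. A \emph{letter} is a $1$-morphism $X_i$ with $X$ irreducible and not a unit. A \emph{word} is a composable sequence of letters. It is \emph{closed} if it ends at the ideal where it begins. Neighboring letters of incomparable heights can be \emph{swapped}. A word is \emph{reduced} if no swaps bring two letters of equal height together.

By crossings and the fusion rules of $\mc L$, each word splits into reduced words. The same splitting holds in the graph product of copies of $L$ in which two copies commute when their heights are incomparable. In that graph product, reduced words are irreducible, and two of them are isomorphic only if they differ by swaps \cite{CaFi17}. We call the dimensions of intertwiner spaces in the graph product \emph{expected}.

A \emph{relation} is a non-empty closed reduced word which contains the unit in $\B$. A realization is \emph{full} if it has no relations, and \emph{separated} if it has none of length at most two. In a separated realization, Frobenius reciprocity gives, for $a\neq b$,
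\begin{equation}
\label{eq:sep}
\Hom(X_aY_b,X'_aY'_b)=\Hom(X,X')\otimes\Hom(Y,Y').
\end{equation}
We say that $\K_a$ and $\K_b$ \emph{commute} at $I$ if they admit natural multiplicative unitary crossings. For a $1$-morphism $x$, we write $\K_ax\subseteq x\K_c$ if for each $X\in\K_a$ there is $Z\in\K_c$ with $Xx\cong xZ$.

\begin{lemma}
\label{lem:cross}
In a separated realization, let $a\neq b$ be free at $I$, with $\K_aU_b\subseteq U_b\K_a$. Then $\K_a$ and $\K_b$ commute at $I$, and their crossings are unique.
\end{lemma}

\begin{proof}
Choose unitaries $XU_b\to U_b\,\alpha(X)$. By \eqref{eq:sep} they make $\alpha$ a fully faithful unitary tensor endofunctor of $\K_a$. By (K1) it is an equivalence. From $U\subseteq UU$ we get $U_b\,\alpha(X)\subseteq U_bU_b\,\alpha^2(X)$. So $\alpha(X)\cong\alpha^2(X)$ for irreducible $X$, and $\alpha\cong\mathrm{id}$ by (K3). Thus $U_b$, and hence each of its powers $Y$, has unitaries $\sigma_X\colon XY\to YX$ which are natural and multiplicative in $X\in\K_a$.

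Let $Y,Y'\in\K_b$ carry any two such systems $\sigma,\sigma'$. For irreducible $X$, the formula
\[g_X(t)\otimes1=\sigma'_X(1\otimes t)\sigma_X^*\]
defines an invertible operator $g_X$ on $\Hom(Y,Y')$, by \eqref{eq:sep}. We have $g_Z=g_Xg_{X'}$ whenever $Z\subseteq XX'$. So $g_U=1$ by (K2), and all $g_X=1$ by (K1). Hence every morphism $Y\to Y'$ intertwines $\sigma$ and $\sigma'$. This lets us restrict the crossings to subobjects of powers of $U_b$, and it proves naturality in $Y$ and uniqueness.
\end{proof}

\subsection{Shortest Relations}

\begin{proposition}
\label{prop:short}
If a realization is separated but not full, then $\K_b$ and $\K_c$ commute at some ideal for two distinct comparable heights $b,c$.
\end{proposition}

\begin{proof}
Let $n\geq3$ be the least length of a relation. Shorter closed words have the expected number of invariants. So does a closed word of length $n$ if one of its rotations is not reduced. In particular, all rotations of a shortest relation are reduced. A reduced word $x$ of length $\ell$ with $2\ell-2<n$ is irreducible: for $\ell\geq2$, two pairs of letters merge in the cyclic word $x\bar x$.

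Suppose $n=2k+1$, and write a shortest relation as $Xx\bar y$ with $x,y$ of length $k$. Then $x$, $y$, $Xx$ and $\bar Xy$ are irreducible. So $Xx\cong y$ and $\bar Xy\cong x$. This forces $\dim X=1$, contrary to (K1). Hence $n=2k$ with $k\geq2$.

\textbf{Step 1.} Let $Xx\bar Z\bar y$ be a relation, with $x,y$ of length $k-1$ and with letters $X,Z$ of heights $a,c$. We claim
\begin{equation}
\label{eq:conj}
\K_ax\subseteq x\K_c.
\end{equation}
By irreducibility, $Xx\cong yZ$ and $\bar Xy\cong x\bar Z$. So $\bar XXx\cong x\bar ZZ$. For irreducible $X'\in\K_a$ and $Z'\in\K_c$, the words $X'x$ and $xZ'$ are irreducible. The objects $X'\in\K_a$ with $X'x\in x\K_c$ are thus closed under subobjects, as well as under sums and products. They include $\bar XX$, so (K1) gives \eqref{eq:conj}.

\textbf{Step 2.} Let $X'\in\K_a$ be any non-trivial irreducible, and write $X'x\cong xZ'$. We claim that $X'x\bar Z'\bar x$ is again a relation. If not, the isomorphism is expected, so $X'x$ and $xZ'$ differ by swaps. Then $a=c$. Further, $x$ contains no letter of a height $b\neq a$ comparable to $a$, as one sees by deleting all heights but $a$ and $b$ from both words. But then $Xx\bar Z$ is not reduced, a contradiction.

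\textbf{Step 3.} The original relation contains two distinct comparable heights, since otherwise $X'x\bar Z'\bar x$ would not be reduced. Choose a closest pair of letters with comparable or equal heights. Swaps make them neighbors, and so their heights differ. After a rotation we may therefore assume that the last letter $Y'$ of $x$ has a height $b\neq c$ comparable to $c$.

Write $x=Yx'=x''Y'$, where $Y$ has height $b_0$. Rotate the relation of Step~2 to
\[Y\,(x'\bar Z')\,\bar Y'\,(\bar x''X').\]
Step~1 and (K2) give $U_{b_0}x'\bar Z'\cong x'\bar Z'U_b$. So $\bar Z'U_bZ'$ shares an irreducible summand with the fixed object $\bar x'U_{b_0}x'$.

As $X'$ varies, $Z'$ takes infinitely many values. Hence $\bar Z_1U_bZ_1$ and $\bar Z_2U_bZ_2$ share a summand for two distinct irreducibles $Z_1,Z_2\in\K_c$. Thus $U_b(Z_1\bar Z_2)U_b(Z_2\bar Z_1)$ contains the unit, while $Z_1\bar Z_2$ does not. We obtain a relation $Z_3U_bZ_4U_b$ with $Z_3,Z_4\in\K_c$, so $n=4$. Step~1 gives $\K_cU_b\subseteq U_b\K_c$, and Lemma~\ref{lem:cross} finishes the proof.
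\end{proof}

The next lemma moves short relations along an edge.

\begin{lemma}
\label{lem:move}
Let $a,b,k$ be distinct and free at $I$, with $k$ incomparable to $a$ and $b$. Let $I'$ be the other end of the edge of height $k$. Suppose that there is no relation of length at most two at $I'$. Let $X,Y,Z\in\K$ be irreducible.
\begin{enumerate}[label=(\alph*)]
\item At $I'$, the product $X_aY_bZ_k$ contains the unit only if $X,Y,Z$ are trivial.
\item If $\Hom(X_a,Y_b)$ or $\Hom(X_aY_b,Y_bX_a)$ is non-zero at $I$, the same space is non-zero at $I'$.
\end{enumerate}
For trivial $Y$, the height $b$ is not needed.
\end{lemma}

\begin{proof}
(a) In a counterexample all three objects are non-trivial. The product of any two is irreducible by \eqref{eq:sep}, hence dual to the third. This is impossible, since all three dimensions exceed one.

(b) Let $(x,y)$ be the pair in question. Composing with $v_k$ or $\bar v_k$ and using crossings, we embed $\Hom(x,y)$ at $I$ into $\Hom(x,y)\oplus\Hom(x,yU_k)$ at $I'$. For the first pair, the second summand vanishes by (a). For the second pair, $\End(Y_bX_aU_k)$ has the same dimension as $\Hom(\bar Y_bY_b,X_a\bar X_aU_kU_k)$, which is one by (a). So $yU_k$ is irreducible and has larger dimension than $x$. Again the second summand vanishes.
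\end{proof}

\subsection{Diagrams}
A \emph{diagram} is a planar string diagram whose regions are labeled by ideals and whose strings are labeled by the $v_i$. Its vertices are crossings, and boxes holding morphisms of $\mc L$ at a single height. A realization assigns a morphism to each diagram.

\begin{lemma}
\label{lem:eval}
The value of a closed diagram is the product, over all heights $i$, of the value in $\mc L$ of its part of height $i$.
\end{lemma}

\begin{proof}
We use induction on the number of heights present. Let $d$ be the largest. Choose a connected component of height $d$ which encloses no other one. The content of one of its bounded faces is a diagram $f$ not involving $d$, and all strings leaving $f$ have heights incomparable to $d$.

Erase from $f$ the parts of heights $i\prec d$, which are closed, and multiply by their values. Add $\{i\mid i\prec d\}$ to the label of each region. This gives a multiple $f'$ of a diagram with the same boundary. By the induction hypothesis, the four inner products between $f$ and $f'$ agree. So $f=f'$.

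After treating all its faces in this way, the component lies in a disc where all other heights are incomparable to $d$. By naturality of the crossings and the Yang--Baxter equation, we can shrink it into one region. There it contributes its value in $\mc L$. Repeating this removes the height $d$.
\end{proof}

\section{\texorpdfstring{Classification\\{[Main Theorem~\ref*{main2}]}}{Classification}}

We keep the assumptions of Section~\ref{sec:real}, and try to construct inductively a partial order on $[0,n]$ with a full realization $R_n$. We require that $R_n$ restrict to $R_{n-1}$ on the ideals not containing $n$, and to the translate of $R_{n-1}$ on those containing $0$. The given copy of $\mc L$ is $R_0$.

\subsection{The Inductive Step}
Suppose that $R_{n-1}$ is constructed. Order $[0,n-1]$ as in $R_{n-1}$, order $[1,n]$ by translation, and declare $0\prec n$. This is a partial order. Each edge, square or cube lies among the ideals containing $0$ or among those not containing $n$. So $R_{n-1}$ and its translate glue to a realization $R'$. Since both parts are full, every relation of $R'$ involves both heights $0$ and $n$.

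\begin{proposition}
\label{prop:step}
If $R'$ is separated, then $R_n$ exists.
\end{proposition}

\begin{proof}
If $R'$ is full, put $R_n=R'$. Otherwise Proposition~\ref{prop:short} gives two comparable heights which commute. This is a relation, so the heights are $0$ and $n$. As both are free at some ideal, no $k$ satisfies $0\prec k\prec n$. So we may delete the pair $0\prec n$ from the order.

Consider the old ideals $J\cup\{0\}$, with $0,n\notin J$, at which both $0$ and $n$ are free. They are connected to each other by edges whose heights are incomparable to $0$ and $n$. By Lemmas~\ref{lem:move} and~\ref{lem:cross}, $\K_0$ and $\K_n$ commute at all of them.

These crossings satisfy the Yang--Baxter equation with each connecting edge, say of height $k$. Indeed, by Lemma~\ref{lem:move}~(a), composition with $v_k$ is fully faithful on the category generated by $\K_0$ and $\K_n$. So moving the crossings through $v_k$ defines crossings at the other end of the edge. By uniqueness they are the given ones.

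The new ideals are the sets $J\cup\{n\}$. At $J\cup\{0\}$ we have a fully faithful tensor functor on $\K\boxtimes\K$. Extend it to $\mc L\boxtimes\mc L$ by the universal property of $\B$. Concretely, the Q-systems $\bar v_0v_0$ and $v_n\bar v_n$ give back the objects $J$ and $J\cup\{0,n\}$, and their product defines the object $J\cup\{n\}$.

The strings of heights incomparable to $0$ and $n$ are transformations between these functors. Their boxes and crossings are modifications. So they extend as well, with all identities between them. Apart from $0$ and $n$, only such heights are free at $J\cup\{n\}$. We have therefore obtained a realization $R_n$ of the new order.

We show that $R_n$ is separated. There is no relation in the heights $0$ and $n$ alone, since a functor on $\mc L\boxtimes\mc L$ which is fully faithful on one corner is so on all. Any other relation of length at most two must use a new edge. We move it by Lemma~\ref{lem:move}.
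\begin{itemize}
\item If it lies at $J$, it involves $n$ but not $0$. Move it along the height $0$ to $J\cup\{0\}$. There all edges are old, so it does not exist.
\item If it lies at $J\cup\{0,n\}$, it involves $0$ but not $n$. Move it along the height $n$ to $J\cup\{0\}$.
\item If it lies at $J\cup\{n\}$, move it along a height in $\{0,n\}$ which it does not involve. This leads to one of the two ideals just treated.
\end{itemize}

If $R_n$ were not full, Proposition~\ref{prop:short} would give $U_bU_c\cong U_cU_b$ for comparable heights with $\{b,c\}\neq\{0,n\}$. The same moves carry this relation to old edges. This is impossible, as it does not involve both $0$ and $n$.
\end{proof}

\subsection{The Semigroup Case}

\begin{proposition}
\label{prop:semi}
If $R_n$ exists for all $n$, then $G$ is a twist of the easy quantum group of some $\mc I_D$.
\end{proposition}

\begin{proof}
The orders combine to a translation invariant partial order on $\Z$. By transitivity, $\{d\mid0\prec d\}$ is closed under addition. Let $D$ be this set, with $0$ added if $L=O_N^+$.

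Consider diagrams whose boundary is a word in $u$ and $\bar u$, and whose boxes hold pairings. The pairing traced out by such a diagram lies in $\mc I_D$, since strings of distinct comparable heights do not meet.

Conversely, draw $p\in\mc I_D$ with straight chords in a disc. For each height, replace each connected union of chords of that height by a single box inside its convex hull. Distinct unions of equal or comparable heights have disjoint convex hulls, so only incomparable heights cross. For $i\prec j$, each region cut out by the strings of heights $i$ and $j$ reaches the boundary, where the labels are initial segments. So all labels are ideals, and we have a diagram for $p$.

By Lemma~\ref{lem:eval}, the values of diagrams in $\Rep G$ have the same inner products as the corresponding tensors $T_p$, where each closed loop counts as a factor $N$. The values are also invariant under translation of heights. Sending $T_p$ to the value of its diagram therefore defines a faithful unitary tensor functor to $\Rep G$. It is full: every word splits into reduced words by linear combinations of diagrams, and no non-empty reduced word contains the unit.
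\end{proof}

\subsection{The Periodic Case}

\begin{proposition}
\label{prop:per}
If $R'$ is not separated at step $w$, then $G$ is a twist of the easy quantum group of $\mc S_w^+$ when $L=O_N^+$, and of $\mc S_w$ or $\mc S_w^*$ when $L=U_N$.
\end{proposition}

\begin{proof}
There are letters with $X_0\cong Y_w$ at an ideal $I$ where both $0$ and $w$ are free. This isomorphism persists along every edge whose height $l$ is incomparable to $0$ and $w$. Indeed, at the other end $X_0\subseteq Y_w\oplus Y_wU_l$, and $Y_wU_l$ is irreducible of larger dimension.

Suppose $0\prec k$ for some $k<w$, and take $k$ minimal. Then $k$ is incomparable to $w$. The predecessors of $k$ outside $I$ are incomparable to $0$ and $w$. Adding them, we may assume that $k$ is free at $I$ as well. Then
\[X_0U_k\cong Y_wU_k\cong U_kY_w\cong U_kX_0,\]
which is a relation not involving $w$. This is impossible. So the heights in $[0,w-1]$ are pairwise incomparable, and so are those in $[1,w]$. We may thus take $I=\{0\}$, which is the object $1$. By (K1), $\K_0=\K_w$ there.

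At the object $0$, the categories $\K_0,\dots,\K_{w-1}$ generate a full subcategory $\mc D\cong\K^{\boxtimes w}$ of $\Rep G$. At the object $1$ they generate the same category as $\K_1,\dots,\K_w$, which is again $\mc D$. Hence $u\mc D\bar u$ and $\bar u\mc Du$ lie in $\mc D$. So $\mc D$ is the whole part of degree zero, and the full $2$-subcategory on $\{0,1\}$ is $\mc L\boxtimes\K^{\boxtimes(w-1)}$.

This $2$-category and the translation $\tau\colon\End(0)\to\End(1)$ determine $(\Rep G,u)$. Indeed, $\B$ is the completion of $\End(0)$, so this restriction determines the autoequivalence $\tau$ of $\B$. And $\Rep G$ is the sum of the categories $\Hom(0,\tau^k0)$, with product $X\,\tau^k(Y)$ for $X$ of degree $k$.

Now $\tau$ permutes the $w$ factors cyclically. By uniqueness of crossings it is determined by its restrictions to the factors. Changing the identifications of the last $w-1$ factors with $\K$, we can make all but one of these restrictions the identity. By (K3), this leaves one possibility for $L=O_N^+$ and two for $L=U_N$.

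They are realized as follows. In $\mc O(L^w)\rtimes\Z$ let $zv^{(i)}z^{-1}=v^{(i+1)}$, where $v^{(w)}$ means $v^{(0)}$ or $\bar v^{(0)}$. Take $v^{(0)}z$ as fundamental representation. In a word of degree zero, a white or black point of height $i$ contributes $v^{(i)}$ or $\bar v^{(i)}$, respectively. So the invariants are spanned by $\mc S_w^+$ for $L=O_N^+$, and by $\mc S_w$ or $\mc S_w^*$ for $L=U_N$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main2}]
(a) Existence follows from Main Theorem~\ref{main1} and Propositions~\ref{prop:step}--\ref{prop:per}. The planar algebra determines $L$. Each step of the construction is unique up to isomorphism, and for the listed categories it returns their own parameters. So $D$ and $w$ are invariants of $(\Rep G,u)$. Finally, for $L=U_N$, the composite of the $w$ restrictions of $\tau$ carries the Q-system $v\bar v$ to $\bar vv$ in the case of $\mc S_w^*$, but not in the case of $\mc S_w$.

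(b) By Main Theorem~\ref{main1}, the planar algebra of $G$ is isomorphic to that of $O_N$. For odd $N$ the determinant gives a one-dimensional representation $z$ of $G$ of degree one. Then $uz^{-1}$ generates a full subcategory $\K_0\cong\Rep SO_N$. Put $\K_i=z^i\K_0z^{-i}$. These categories generate the part of degree zero.

The category $\Rep SO_N$ satisfies (K1)--(K3), with $U$ the adjoint representation and with no non-trivial autoequivalence. So two of the $\K_i$ either coincide or share only the unit. Index the distinct ones by $\Z/w\Z$ with $w\geq0$, and join two indices if the categories commute.

The arguments of Section~\ref{sec:real} now apply with a single object in place of the ideals, and with ``joined'' in place of ``incomparable''. Crossings are unique by Lemma~\ref{lem:cross}. They satisfy the Yang--Baxter equation by the argument in Proposition~\ref{prop:step}, with $U_k$ in place of $v_k$. By Proposition~\ref{prop:short} there are no relations. In the proof of Lemma~\ref{lem:eval} one may take any index as $d$ and erase the indices not joined to it. Hence the part of degree zero is the representation category of the graph product. By (K3) and uniqueness of crossings, conjugation by $z$ is isomorphic to translation. So $\Rep G$ is the category of the crossed product.
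\end{proof}

\section{Concluding Remarks}
\label{sec:remarks}

\subsection{A Continuous Family of Twists}
\label{sub:examples}
Let $\zeta\in\T$ and put $\alpha=-2\operatorname{Im}\zeta/N$ and $\beta=\sqrt{1-\alpha^2}$. Let $Q$ be $N$ times the projection onto $\sum_a(a,a)$. Define an $H_N$-invariant operator on $V\otimes V$ by
\[R_\zeta=i\alpha(1+Q)+\beta\,T_{(12)}+(\zeta-i\alpha-\beta)\,T_\delta.\]
Its eigenvalues are $i\alpha\pm\beta$, $\zeta$ and $\bar\zeta$, so it is unitary. It is also invariant under rotation. Hence it defines crossings between two copies of $\mc L$ for $L=O_N^+$.

For $D=\{0,2,3,\dots\}$, only consecutive heights are incomparable, so there are no cubes. Lemma~\ref{lem:eval} holds equally for realizations in Hilbert spaces. Placing $R_\zeta$ at every square thus gives a unitary fiber functor on the category of $\mc I_D$, and so a twist $G_\zeta$ with $\T H_N\subseteq G_\zeta\subseteq U_N^+$.

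Under $G_\zeta$, the space $\End(V\otimes V)$ has four inequivalent irreducible summands, of dimensions $1$, $N^2-1$, $N^2-1$ and $(N^2-1)^2$. Its two invariant subspaces of dimension $N^2$ are $M_N(\C)\otimes1$ and $R_\zeta^*(M_N(\C)\otimes1)R_\zeta$. The second determines the $H_N$-invariant unitary $R_\zeta$ up to a scalar, and hence it determines $\zeta$. So the $G_\zeta$ already differ in their invariants with eight legs. In particular, all but finitely many of them are non-easy.

\subsection{Comparison with Previous Research}
The easy orthogonal quantum groups were classified by Raum and Weber \cite{RaWe16}. The non-hyperoctahedral easy unitary ones, which include those listed in Section~\ref{sec:main}, were classified by Mang and Weber \cite{MaWe1,MaWe2,MaWe3}. Banica's classification between $H_N$ and $U_N^+$ \cite{Ba19} assumes easiness and further axioms.

Without easiness, Banica, Bichon, Collins and Curran \cite{BBCC13} proved that $O_N$ is maximal in $O_N^*$. They conjectured that $O_N^*$ is the only quantum group strictly between $O_N$ and $O_N^+$. For large $N$ this is contained in the Corollary. Relations with few summands or few legs are treated in \cite{Ba18,Mc26}. Other non-easy examples are constructed in \cite{GrWe19,Ma18}.

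Several ingredients have precedents. Bounding a singular value through its multiplicity, as in Proposition~\ref{prop:bound}, follows Sarnak and Xue \cite{SaXu91}. The role of through blocks in the representation theory of easy quantum groups is developed in \cite{FrWe16}. Crossed product models for half-liberations are due to Bichon and Dubois-Violette \cite{BiDu13} and to Banica and Bichon \cite{BaBi17}. The link between $\mc I_D$ and graph products appears in Mang's thesis \cite{MangPhD}. The reconstruction in Proposition~\ref{prop:per} is the principle of graded extension theory \cite{ENO10}, applied to the group $\Z$.

\subsection{Further Questions}
\begin{enumerate}[label=(\arabic*),wide]
\item What is the least $N_0$? The Weyl group of type $F_4$ contains $H_4$ and is not monomial, so $N_0\geq5$.
\item Which quantum groups occur in Main Theorem~\ref{main2}~(b) for even $N$? There the determinant is an invertible object of $\Rep PO_N$, and (K1) fails.
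\item Can $H_N$ be replaced by $S_N$ in Main Theorem~\ref{main2}~(a)? The reduction to the planar algebra uses no symmetry beyond the scalars, but our proof of Lemma~\ref{lem:both} needs the sign changes.
\end{enumerate}

\end{document}
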